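\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rd}{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}
\title[Rational lattices in arbitrary dimension]{Zaremba index and periodic $L_2$ discrepancy of rational lattices in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational lattices, also known as rank-1 lattice point sets, in dimension $d\ge3$. The classical existence theorems provide $N$-point lattices with Zaremba index of order $N/(\log N)^{d-1}$, whereas the higher-dimensional form of Zaremba's conjecture predicts the order $N/(\log N)^{d-2}$. We show that the conjectured exponent is attained in every dimension: each large dyadic interval contains an $N$ which admits a lattice with Zaremba index at least $N/(\log N)^{d-2+o(1)}$.

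The periodic and extreme $L_2$ discrepancies of these lattices are at most $(\log N)^{d-3/2+o(1)}$, in place of the order $(\log N)^{d-1}$ that follows from Bakhvalov's theorem of 1959.
\end{abstract}

\maketitle

\section{Introduction}

For $N\ge2$ and $g\in\ZZ^d$ the {\it rational lattice} with generating vector $g$ is the point set
$$\cP(g,N)=\{\{kg/N\}\ :\ k=0,1,\dots,N-1\}\subset[0,1)^d,$$
where fractional parts are taken in each coordinate. Its quality is governed by the {\it dual lattice} $L=\{h\in\ZZ^d: h\cdot g\equiv0 \pmod N\}$. With $r(h)=\prod_k\max(1,|h_k|)$ one puts
$$\varrho(g,N)=\min_{h\in L\setminus\{0\}}r(h)\qquad\mbox{and}\qquad P_\alpha(g,N)=\sum_{h\in L\setminus\{0\}}r(h)^{-\alpha}.$$
The first quantity is the {\it Zaremba index}. The second is the worst-case integration error in the Korobov class of smoothness $\alpha>1$ (see \cite{DKP,Nie92}).

The {\it periodic $L_2$ discrepancy} $L_{2,N}^{\rm per}$ is the $L_2$ norm of the unnormalized local discrepancy over all axis-parallel boxes on the torus. Restricting to boxes inside the unit cube gives the {\it extreme $L_2$ discrepancy} $L_{2,N}^{\rm extr}\le L_{2,N}^{\rm per}$. By the formula in terms of exponential sums (see \cite[Proposition~3]{HKP}),
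\begin{equation}\label{per}
(L_{2,N}^{\rm per}(\cP(g,N)))^2=\frac{N^2}{3^d}\sum_{h\in L\setminus\{0\}}\ \prod_{k:\,h_k\ne0}\frac{3}{2\pi^2h_k^2}\asymp N^2P_2(g,N).
\end{equation}

In the plane the situation is well understood. Fibonacci lattices have Zaremba index of order $N$. Hinrichs, Kritzinger and Pillichshammer \cite{HKP} found exact formulas for both discrepancies of plane rational lattices, and for Fibonacci lattices these have the optimal order $\sqrt{\log N}$.

Much less is known for $d\ge3$. The averaging arguments of Korobov \cite{Kor}, Bakhvalov \cite{Bak} and Hlawka \cite{Hla} give, for prime $N$, vectors $g$ with
\begin{equation}\label{classical}
\varrho(g,N)\gg\frac{N}{(\log N)^{d-1}}\qquad\mbox{and}\qquad P_\alpha(g,N)\ll\frac{(\log N)^{\alpha(d-1)}}{N^\alpha}.
\end{equation}
Zaremba \cite{Zar74} extended the first bound to composite $N$. It is conjectured that $\varrho(g,N)\gg N/(\log N)^{d-2}$ can be achieved for every $N$ (see \cite[Section~4]{Nie78}). For $d=2$ this is Zaremba's conjecture on bounded partial quotients \cite{Zar72}. For that case we refer to Bourgain and Kontorovich \cite{BK}, to Moshchevitin, Murphy and Shkredov \cite{MMS}, and to the preprints of Shkredov \cite{Shk} and Zhang \cite{Zha}, which announce its solution. In the related problem for pairs of real numbers, Badziahin \cite{Bad} saved almost a full logarithm. For rational lattices with $d\ge3$ we know of no improvement of the exponents in \eqref{classical} in the literature, even along a sequence of moduli.

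Here we reach the conjectured exponent $d-2$ in every dimension. The results are stated in Section~\ref{sec:res}. Sections~\ref{sec:weights} and~\ref{sec:count} contain auxiliary material. The main theorem is proved in Section~\ref{sec:main}, up to two propositions whose proofs fill Sections~\ref{sec:S} and~\ref{sec:Q}.

\section{Bounds for rational lattices}\label{sec:res}

\begin{thm}\label{thm1}
Let $d\ge3$ and $\theta>0$. For every sufficiently large $X$ there exist an integer $N\in[X/2,X]$ and a vector $g\in\ZZ^d$, with all components coprime to $N$, such that
$$\varrho(g,N)\ge\frac{N}{(\log N)^{d-2+\theta}}\qquad\mbox{and}\qquad P_2(g,N)\le\frac{(\log N)^{2d-3+\theta}}{N^2}.$$
The number of such $N$ is at least $X^{1-o(1)}$.
\end{thm}

From \eqref{per} and the inequality $P_\alpha\le\varrho^{2-\alpha}P_2$ we obtain the following consequence.

\begin{cor}\label{cor1}
The lattices $\cP=\cP(g,N)$ from Theorem~\ref{thm1} satisfy
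$$L_{2,N}^{\rm extr}(\cP)\le L_{2,N}^{\rm per}(\cP)\le(\log N)^{d-3/2+\theta/2},$$
and, simultaneously for all $\alpha\ge2$,
$$P_\alpha(g,N)\le N^{-\alpha}(\log N)^{\alpha(d-2)+1+(\alpha-1)\theta}.$$
\end{cor}

\begin{rem}\rm
For $d=2$ and $\theta=0$ these are the exponents of the Fibonacci lattice. Theorem~\ref{thm1} falls short of the full conjecture in two respects: it loses a factor $(\log N)^{o(1)}$, and the modulus cannot be prescribed. Whether rational lattices with $d\ge3$ can reach Roth's order $(\log N)^{(d-1)/2}$ remains open.
\end{rem}

\noindent{\bf Brief discussion of the method.} We take $L=B\ZZ^d$ for a random integer matrix $B$. The dyadic boxes covering the hyperbolic cross are indexed by the points of a simplex. The expected number of boxes containing a forbidden vector is nearly $\log N$, so we must show that a very rare event occurs.

On the part of the simplex where the $i$th side of the box is the longest, the conditions hardly depend on the $i$th row of $B$. Hence we have to count cliques in a sparse $(d-1)$-uniform hypergraph. We cut each part again according to the second longest side. On the resulting sectors two rows may be treated as real, so that ${\rm SL}_2(\RR)$ acts. The main point is that a sector becomes quasirandom once a strip along its boundary is removed. A wide strip gives high accuracy but discards many conditions. We therefore narrow the strips in finitely many steps, and use each stage as a pseudorandom majorant for the next.

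Several ingredients are borrowed. The decoupling of two sets of conditions across a gap appears for $d=2$ in \cite{MMS,Shk}. Lemma~\ref{lem:local} follows the induction in the local lemma \cite{EL}. Lemma~\ref{lem:count} is a variant of the densification argument of Conlon, Fox and Zhao \cite{CFZ}. Section~\ref{sec:S} uses the shearing argument behind relative property (T) (see \cite{BHV}) and a concatenation of directions in the spirit of \cite{TZ}.

\section{Weights on spaces of lattices}\label{sec:weights}

We fix $d\ge3$ and an integer $n\ge5$; implied constants may depend on both. Put
$$m=\log X,\qquad \kappa=1/n,\qquad \varepsilon=m^{-(d-2)-4\kappa},\qquad\delta_0=\varepsilon^{1/d},$$
where $m$ is large. The rows of a $d\times d$ matrix $B$ are $v_1,\dots,v_d$, and the $e_{kl}$ are the matrix units.

\medskip\noindent{\bf Positions and cells.} A {\it position} is a vector $u\in\RR^d$ with $\sum_ku_k=m$. For $u\in\RR^d$ let
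$$a_u={\rm diag}(e^{-u_1},\dots,e^{-u_d}),\qquad\|E\|_u=\max_{k,l}|E_{kl}|e^{u_l-u_k}.$$
For $0<\delta\le1$ let $\cC_\delta$ be the set of positions $u\in\frac md(1,\dots,1)+\ZZ^d$ with $\delta e^{u_k}\ge1$ for all $k$. It has $O(m^{d-1})$ elements, and $O(m^{d-2})$ with a given value of $u_k-u_l$, $k\ne l$. The elements of $\cC=\cC_{\delta_0}$ are called {\it cells}. Rounding logarithms up shows that
\begin{equation}\label{cover}
r(h)\le e^{-d}\delta^dX\quad\Longrightarrow\quad|a_uh|_\infty\le\delta\ \mbox{ for some }u\in\cC_\delta .
\end{equation}
For a position $b$ and $T\ge0$ we consider the cones of positions
$$Q_k^T(b)=\{u:\ u_k-b_k\ge u_l-b_l+T\mbox{ for all }l\ne k\},\qquad Q_k(b)=Q^0_k(b).$$
If $E$ vanishes outside row $k$ and the diagonal, then $\|E\|_u\le\|E\|_b$ for $u\in Q_k(b)$. If the diagonal vanishes too, then $\|E\|_u\le e^{-T}\|E\|_b$ for $u\in Q^T_k(b)$.

Fix a smooth $\beta:\RR\to[0,1]$ with $\beta=0$ on $[0,1/2]$ and $\beta=1$ on $[1,\infty)$. For $u\in\cC_\delta$ and $A\subseteq\cC$ put
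\begin{gather*}
\Theta_{u,\delta}(B)=\sum_{x\in\ZZ^d\setminus\{0\}}\Big(\frac{d+1}{1+|a_uBx|^2/\delta^2}\Big)^d,\qquad\phi_{u,\delta}=\min(\Theta_{u,\delta},m^{2d}),\\
w_A=\exp\Big(-m^2\sum_{u\in A}\beta(\Theta_{u,\delta_0})\Big).
\end{gather*}
Each nonzero $h\in B\ZZ^d$ with $|a_uh|_\infty\le\delta$ contributes at least $1$ to $\Theta_{u,\delta}$. With $\partial_Ef(B)=\frac{\rd}{\rd s}f(e^{sE}B)|_{s=0}$ we have
\begin{equation}\label{lip}
|\partial_E\log\Theta_{u,\delta}|\ll\|E\|_u,\qquad|\partial_E\log w_A|\le m^{d+2}\max_{u\in A}\|E\|_u,
\end{equation}
and $e^{-m^{d+2}}\le w_A\le1$.

\medskip\noindent{\bf Matrices with one or two real rows.} For $J=\{i\}$ or $J=\{i,j\}$ let $\cX_J$ be the set of real matrices of determinant $X$ whose rows outside $J$ are integral, modulo right multiplication by $\Gamma={\rm SL}_d(\ZZ)$. It carries the measure obtained from Lebesgue measure times counting measure by disintegration along the determinant.

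The integral rows map $\ZZ^d$ onto a sublattice of $\ZZ^{d-|J|}$, of index $q$ say. We can bring them into the form $(0\,|\,M)$. Then the real rows are $(P\,|\,Y)$, where $|\det P|=X/q$ and the columns of $Y$ are uniformly distributed modulo $P\ZZ^{|J|}$. So each sublattice carries a mass proportional to $q^{-d}$. There are at most $q^{d-2+o(1)}$ sublattices of index $q$, and we normalize the total mass to $1$. The part $q=1$ is denoted by $\cY_J$.

For a given sublattice, the mean number of nonzero $h\in B\ZZ^d$ with $|h_k|\le H_k$ for all $k$ is
$$\ll qX^{-1}\prod_{k\in J}H_k\prod_{k\notin J}\max(1,H_k).$$
This follows by averaging over $Y$, and from Siegel's mean value theorem for the vectors supported on $J$ if $|J|=2$. Let $\lambda_b(B)=\min_{x\ne0}|a_bBx|_\infty$. For $u\in\cC_\delta$, positions $b\ge0$ and $R\ge1$ we deduce
\begin{equation}\label{mean}
\int_{\cY_J}\Theta_{u,\delta}\ll\delta^d,\qquad{\rm meas}\{\lambda_b<1/R\}+{\rm meas}\{q>R\}\ll R^{-1/2}.
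\end{equation}

For the rest of this section we fix $i\ne j$ and take means and norms with respect to the probability measure on $\cY_{ij}$. The {\it level} of $u$ is $u_i-u_j$. Let $Z_A$ be the mean of $w_A$, and define
$$\nu_A=w_A/Z_A\ \mbox{ on }\cY_{ij},\qquad\nu_A=1\ \mbox{ on }\cX_{ij}\setminus\cY_{ij}.$$
We use the self-adjoint averaging operators
$$U_tf(B)=\frac12\int_\RR f((I+xe^{-t}e_{ji})B)\,e^{-|x|}\rd x,$$
and $V_t$, defined in the same way with $xe^te_{ij}$ in place of $xe^{-t}e_{ji}$.

\begin{lem}\label{lem:gap}
For $p\ge2$ and $S\ge0$ we have $\|U_tV_{t+S}f-\EE f\|_p\ll e^{-S/(2p)}\|f\|_p$.
\end{lem}

\begin{proof}
The space $\cY_{ij}$ is a torus bundle over ${\rm SL}_2(\RR)/{\rm SL}_2(\ZZ)$. The representation of ${\rm SL}_2(\RR)$ on its functions of mean zero is tempered. For functions on the base this is the absence of exceptional eigenvalues for the modular group (see \cite{Iwa}). The nonzero Fourier modes of the fibres give representations induced from abelian subgroups.

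Hence for $p=2$ it suffices to bound $\|U_tV_{t+S}\|$ in the regular representation. By conjugation we may assume $t=-S/2$. Let $C$ be the set of group elements whose first column $(y_i,y_j)$ has $|y_j|\le|y_i|$. For $|x|>2$, the element $I+xe_{ji}$ moves $C$ off itself, and $I+xe_{ij}$ does the same with the complement $C'$. Thus $\|U_t1_C\|^2=\|1_CU_t^21_C\|\ll e^{-S/2}$, and likewise $\|1_{C'}V_{t+S}\|^2\ll e^{-S/2}$. This settles $p=2$. Interpolation with $p=\infty$ gives the rest.
\end{proof}

Let $u'$ arise from $u$ by replacing $u_i$ with $\min(u_i,u_j+t)$. If $E$ has trace zero and vanishes outside the rows $i,j$, then
\begin{equation}\label{lipU}
|\partial_E\log U_t\nu_A|\le m^{O(1)}\Big(e^t|E_{ji}|+\max_{u\in A}\|E\|_{u'}\Big).
\end{equation}
Indeed, conjugation by $I+ze_{ji}$ with $z=xe^{-t}$ turns $E$ into
$$E+z(e_{ji}E-Ee_{ji})-z^2E_{ij}e_{ji}.$$
We treat the $(j,i)$ entry by integration by parts in $x$, and the other entries by \eqref{lip}. Powers of $x$ cost only $m^{O(1)}$, because the bounds on $w_A$ allow us to discard $|x|>m^{d+3}$.

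\begin{lem}\label{lem:local}
Let $p\ge2$ be fixed and $\tau=(\log m)^2$. For large $m$ and all $A\subseteq\cC$ the following holds.
\begin{enumerate}[{\rm (a)}]
\item If $A'\subseteq A$, then $Z_A\ge e^{-O(\varepsilon|A\setminus A'|)}Z_{A'}$, and so $\nu_A\le e^{O(\varepsilon|A\setminus A'|)}\nu_{A'}$.
\item If $S\ge\tau$ and all cells of $A$ have level at least $t+S$, then $\|U_t\nu_A-1\|_p\le e^{-S/(5p)}$.
\item $\EE[\nu_A\phi_{u,\delta}]\ll\delta^d$ for $\delta_0\le\delta\le1$ and $u\in\cC_\delta$.
\item If $A$ is split at some level into a lower part $A^-$ and an upper part $A^+$, then $Z_{A^-}Z_{A^+}\le4Z_A$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $|A|$, for both orders of $i,j$. The empty set is covered by \eqref{mean}. Since $1-w_{\{u\}}\le2\phi_{u,\delta_0}$, part (a) follows from (c) for proper subsets. In particular, deleting the cells of $O(\tau)$ levels from $A$ changes $Z_A$ by a factor of at most $2$.

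For (b) we may assume that $t_0=t+S$ is the lowest level in $A$. Let $A'$ consist of the cells of level at least $t_0+\tau$. Then $h=U_{t_0}\nu_A\le2U_{t_0}\nu_{A'}$, so $\|h\|_p\le4$. Comparing kernels gives $U_t\nu_A=(1+O(e^{-S}))U_th$. By \eqref{lipU} we have $V_{t_0-S/2}h=(1+O(m^{O(1)}e^{-S/2}))h$. Now Lemma~\ref{lem:gap} gives $\|U_t\nu_A-1\|_p\ll e^{-S/(4p)}$, which implies (b).

Let $t$ be the level of $u$ in (c), or the splitting level in (d). Let $\phi=\phi_{u,\delta}$ or $\phi=1$. Let $A_+$ and $A_-$ consist of the cells of $A$ of level at least $t+2\tau$ and at most $t-2\tau$, respectively. By \eqref{lip}, $U_{t+\tau}$ changes $\nu_{A_-}\phi$ by a factor $1+o(1)$. By \eqref{lipU}, $V_{t-\tau}$ changes $\phi\,U_{t+\tau}\nu_{A_+}$ by a factor $1+o(1)$. So (b) and its mirror image give, for some $c>0$,
\begin{align*}
\EE[\nu_{A_-}\phi\,\nu_{A_+}]&=(1+o(1))\,\EE[V_{t-\tau}\nu_{A_-}\cdot\phi\cdot U_{t+\tau}\nu_{A_+}]\\
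&=(1+o(1))\,\EE\phi+O(e^{-c\tau}).
\end{align*}
For $\phi=1$ we get $Z_A\ge\frac12Z_{A_-\cup A_+}\ge\frac14Z_{A_-}Z_{A_+}$, which implies (d). It also gives $\nu_A\le4\nu_{A_-}\nu_{A_+}$. So (c) follows from \eqref{mean}, with a constant that does not depend on the induction hypothesis.
\end{proof}

\section{Counting with sparse weights}\label{sec:count}

From now on $m$ runs through an arbitrary sequence tending to infinity, and all objects may depend on $m$. Since one may always select the worst object, our estimates are uniform. A {\it scale} is one of the numbers $m^\kappa,m^{2\kappa},m^{3\kappa},\dots$. At scale $T$, a quantity is {\it tame} if it is bounded by $e^{o(T)}$, and {\it negligible} if it is $O(e^{-cT})$ for some $c>0$. A quantity is negligible if and only if it is $O(1/R)$ for every tame $R\ge1$. We write $x\approx y$ if $x-y$ is negligible.

\medskip\noindent{\bf A counting lemma.} Let $\cB_1,\dots,\cB_d$ be probability spaces. A function $f$ of {\it type} $k$ is a function on $\prod_{l\ne k}\cB_l$. Its {\it cut norm} is the supremum of $|\EE[f\prod_{l\ne k}G_l]|$, where each $G_l$ is of type $k$, bounded by $1$ and independent of the $l$th variable.

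A {\it pattern} consists of finitely many independent variables, each ranging over one of the $\cB_l$, and a set of distinct {\it edges}. An edge of type $k$ contains one variable from each $\cB_l$ with $l\ne k$. Nonnegative functions $\nu_1,\dots,\nu_d$ of types $1,\dots,d$ are {\it pseudorandom} if $\EE\prod_e\nu_e\approx1$ for every fixed pattern. Here $\nu_e$ is the function of the type of $e$, evaluated at the variables of $e$.

\begin{lem}\label{lem:count}
Let $\nu_1,\dots,\nu_d$ be pseudorandom and let $R$ be tame. Suppose that the edges of a fixed pattern carry functions with $|f_e|\le R(1+\nu_e)$, and that some $f_{e_0}$ has negligible cut norm. Then $\EE\prod_ef_e\approx0$.
\end{lem}

\begin{proof}
The functions $(1+\nu_k)/2$ are pseudorandom too. So we may assume $\nu_k\ge1/2$ and $|f_e|\le\nu_e$. For a function $f$ on $e_0$, let $f^\otimes$ be the product of its $2^{d-1}$ copies obtained by doubling every variable.

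We first prove the conclusion under the hypothesis $\EE f_{e_0}^\otimes\approx0$ instead. For each variable $x$ of $e_0$ in turn, apply the Cauchy--Schwarz inequality, using as weight the product of the $\nu_e$ over all current edges without $x$. This doubles $x$ and replaces the functions on those edges by their majorants. In the end a power of $\EE\prod_ef_e$ is bounded by a constant times $\EE[f_{e_0}^\otimes W]$. Here $W$ is the conditional expectation, given the doubled variables, of a product of majorants, each of which involves a further variable. Pseudorandomness gives $\EE[\nu_{e_0}^\otimes(W-1)^2]\approx0$. So $W$ may be replaced by $1$, as required.

Now we use induction on the number of edges $e\ne e_0$ for which $f_e$ is not bounded by $1/2$. If there are none, we fix the variables outside $e_0$ and use the definition of the cut norm. Otherwise take such an edge $e$. Let $D$ and $\bar D$ be the conditional expectations of $\prod_{e'\ne e}f_{e'}$ and $\prod_{e'\ne e}\nu_{e'}$, given the variables of $e$. Then
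$$(\EE[f_eD])^2\ll\EE[\nu_eD^2]\approx\EE D^2,$$
by the first part applied to $\nu_e-1$ in a doubled pattern. We have $|D|\le\bar D$ and $\|\bar D-1\|_2\approx0$. Hence $\EE D^2\approx\EE[DD']$, where $D'$ is the truncation of $D$ to $[-1,1]$. This is twice the original expectation with $f_e$ replaced by $D'/2$, and the induction hypothesis applies.
\end{proof}

\noindent{\bf Boxes.} Let $T$ be a scale and $b$ a position with $\min_kb_k\ge T/(2d)$. A {\it box at $b$} is a set of matrices $\cB=\cB_1\times\dots\times\cB_d$ with the following properties. Each $e^{-b_k}\cB_k$ is an axis-parallel cube in $\RR^d$ whose points have tame norm and whose side has a tame reciprocal, and $X/2\le\det B\le2X$ on $\cB$. Each row is declared real or integral, and is uniformly distributed in $\cB_k$ or $\cB_k\cap\ZZ^d$ accordingly. We write $B^{(k)}$ for $B$ with row $k$ rescaled so that the determinant becomes $X$.

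In $\cX_J$ we single out an index $i\in J$, the {\it pivot}. A box with real rows $J$ is mapped to $\cX_J$ by $B\mapsto B^{(i)}$. The image measure has a tame density. If the box is small enough, a neighbourhood of its normalized matrices injects into $\cX_J$, so functions supported there can be viewed as functions on $\cX_J$.

Conversely, we can {\it localize} integrals. For every tame $R$ there are boxes at $b$, and nonnegative coefficients of sum at most $2$, such that
\begin{itemize}
\item the combination of the image measures has density at most $2$, and density $1+O(1/R)$ on $\{\lambda_b\ge1/R\}$;
\item on each box, $\det B/X-1$ and $\|B'B^{-1}-I\|_b$ are $O(1/R)$.
\end{itemize}
To see this, let $\psi_0$ be a Lipschitz cutoff to a ball of radius $R^{O(1)}$ in ${\rm SL}_d(\RR)$, equal to $1$ on the reduced bases of all lattices with first minimum at least $1/R$. Put $\psi=\psi_0/\max(1,\sum_{\gamma\in\Gamma}\psi_0(\cdot\,\gamma))$. Multiply $\psi(a_bB^{(i)})$ by a bump of width $1/R$ in $\det B/X$, normalize, and approximate by a step function on a grid of mesh $R^{-C}$ with $C$ large. The same boxes, with comparable coefficients, serve for $\cX_i$ and $\cX_{ij}$.

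Let $f$ be a function on a space in which row $k$ is real, and let $z\in\cB_k$. The {\it frozen} function $f^z$ is $f(B^{(k)})$ with $v_k=z$; it has type $k$. We call $f$ {\it $k$-uniform at $b$} if on every box at $b$ the mean over $z$ of the cut norm of $f^z$ is negligible.

\medskip\noindent{\bf Moves and tests.} A {\it $k$-move} $B\mapsto B'=(I+E)B$ replaces $v_k$ by another vector (integral if $k\notin J$) and rescales the pivot row so that the determinant stays $X$. A function $G$ on $\cX_J$ is {\it $k$-smooth at $b$} if there is a tame $R$ with $|G|\le R$ and $|G(B')-G(B)|\le R\|E\|_b$ for all $k$-moves. A positive function $w$ is {\it $k$-flat at $b$} if there is a tame $R$ with $|\log w(B')-\log w(B)|\le R\|E\|_b$ for all $k$-moves with $\|E\|_b\le1/(2d)$.

We verify these properties by integrating \eqref{lip} or \eqref{lipU}. For instance, $w_A$ is $k$-flat if $A\subseteq Q_k(b)$, and $\phi_{u,\delta}$ is $k$-smooth if $u\in Q_k(b)$. A {\it test} is a product $\prod_{k\ne i}G_k$ in which each $G_k$ is $k$-smooth and $i$-smooth. For $J=\{i,j\}$ we also require that each $G_k$ has Lipschitz constant $e^{O(m)}$ under $j$-moves.

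\begin{lem}\label{lem:test}
Let $w>0$ be a function on $\cX_J$ such that, on every box, $w^z$ is independent of $z\in\cB_i$ up to a factor $\approx1$. If $J=\{i,j\}$, assume that $\log w$ has Lipschitz constant $e^{O(m)}$ under small $j$-moves. If $\int(w-1)G\approx0$ for all tests $G$, then $w-1$ is $i$-uniform.
\end{lem}

\begin{proof}
After subdividing, we may assume that the box is small. Let the $G_k$ be as in the definition of the cut norm, and let $R$ be tame. Choose nonnegative cutoffs $\psi\le1_\cB$ and $\psi'\ge1_\cB-\psi$ with tame Lipschitz constants, such that $\psi'$ has relative mass $O(1/R)$. Integrating over rescalings of the pivot row turns $\psi\prod_kG_k$ and $\psi'$ into tame multiples of tests. So the first is negligibly correlated with $w-1$. The error caused by $\psi$ is at most the relative mass of $(w+1)\psi'$, which is $O(1/R)$.

If $J=\{i,j\}$, we may take the $G_k$ constant in $v_j$ on cubes of side $e^{-Cm}$. We cut off near the boundaries of these cubes in the same way, and put the new cutoffs into the factors with $k\ne j$.
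\end{proof}

\noindent{\bf Majorants.} Now we work in $\cX_i$ at a position $b$. The constant $1$ is a {\it $k$-majorant} of every scale. If $T\le d\min_lb_l$, a function $\nu$ on $\cX_{\{i,k\}}$ is also a $k$-majorant of scale $T$ provided that, at this scale,
\begin{itemize}
\item $\nu$ is $k$-flat and $\nu-1$ is $k$-uniform, and
\item $\nu\le R\nu'$ with $R$ tame and $\nu'$ a $k$-majorant of scale $Tm^\kappa$.
\end{itemize}
This recursion has at most $n$ steps. The mean of two $k$-majorants is again one. A {\it $k$-weight} is a $k$-flat function bounded by a tame multiple of a $k$-majorant.

Suppose that a majorant is given for each $k$. On a box we freeze it at a point $z_k$ which is typical for all the steps of its recursion. Then the frozen majorants are pseudorandom. This follows by downward induction on the scale, since Lemma~\ref{lem:count} lets us replace the factors in a pattern by $1$ one at a time.

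\begin{lem}\label{lem:glue}
Let $T\le d\min_kb_k$. For each $k$ let $w_k$ be a $k$-weight at $b$. For one index $l$ let $w_l'$ be a further $l$-weight such that $w_l-w_l'$ is $l$-uniform. For $k\ne l$ let $G_k$ be $k$-smooth. Then $\int_{\cX_i}\prod_kw_k$ is tame, and
$$\int_{\cX_i}(w_l-w_l')\prod_{k\ne l}w_kG_k\approx0.$$
\end{lem}

\begin{proof}
We use downward induction on $T$. All weights are bounded by tame multiples of majorants $\nu'_k$ of the next scale. For these we have $\int\psi\prod_k\nu_k'\approx\int\psi$ whenever $\psi$ is a bounded Lipschitz function of $\log\lambda_b$. This is trivial if all $\nu_k'=1$, and follows from the induction hypothesis otherwise. The choice $\psi=1$ proves the first claim.

By \eqref{mean} it also follows that, for tame $R$, the set $\{\lambda_b<1/R\}$ contributes at most $R_0R^{-1/2}$ in absolute value, where $R_0$ is tame and independent of $R$. We localize with parameter $R$, and on each box we freeze $v_k$ in the $k$th factor. By flatness and smoothness this causes a total error of the same form. The frozen expectations are negligible by Lemma~\ref{lem:count}. Since $R$ was arbitrary, the lemma follows.
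\end{proof}

\section{The proof of Theorem~\ref{thm1}}\label{sec:main}

For $0\le t\le m$ let $b^i(t)$ be the position whose coordinates other than the $i$th equal $(m-t)/d$. It moves from the centre of the simplex to the $i$th vertex. If $t\le t'$, then $k$-smoothness at $b^i(t)$ implies $k$-smoothness at $b^i(t')$ for $k\ne i$, and the reverse implication holds for $k=i$.

Put $t_\ell=m-m^{1-\ell\kappa}$ for $0\le\ell\le n-1$. For $j\ne i$ and $\ell\le n-2$ we define the {\it sector} and its {\it core} by
\begin{align*}
\Delta_{ij\ell}&=Q_i(b^i(t_\ell))\cap Q_j(b^i(t_{\ell+1})),\\
A^T_{ij\ell}&=\cC\cap Q^T_i(b^i(t_\ell))\cap Q^T_j(b^i(t_{\ell+1})),
\end{align*}
except that $A^T_{ij\ell}=\emptyset$ if $T>m-t_{\ell+1}$. The sectors and the $d$ {\it tips} $Q_i(b^i(t_{n-1}))$ cover all positions. A tip contains $O(m^{\kappa(d-1)})$ cells. For every scale $T$ we have
\begin{equation}\label{size}
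\varepsilon|\cC\cap\Delta_{ij\ell}|\ll m^{-3\kappa}(m-t_{\ell+1}),\qquad|(\cC\cap\Delta_{ij\ell})\setminus A^T_{ij\ell}|\ll Tm^{d-2}.
\end{equation}
Let $\nu^T_{ij\ell}$ be the function $\nu_A$ for $A=A^T_{ij\ell}$ and the pair $i,j$. On $\cX_i$ we put
$$\Pi^T_{i,\ell}=\prod_{s=\ell}^{n-2}\ \prod_{j\ne i}\nu^T_{ijs}.$$
The following two propositions are the heart of the matter. Their proofs are postponed to Sections~\ref{sec:S} and~\ref{sec:Q}.

\begin{prop}\label{prS}
Let $T\le d\min_kb_k$, and let $A\subseteq\cC\cap Q_j^T(b)$ satisfy $\varepsilon|A|\ll m^{-3\kappa}\min_kb_k$. Then the function $\nu_A$ on $\cX_{ij}$ is a $j$-majorant of scale $T$ at $b$.
\end{prop}

\begin{prop}\label{prQ}
The function $\Pi^T_{i,\ell}$ is an $i$-majorant of scale $T$ at $b^i(t_\ell)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose $n$ with $4\kappa<\theta$. We take $T=m^\kappa$ and drop it from the notation. Let $\cB$ be a box at the centre with all rows integral, such that $X^{-1/d}\cB$ is a fixed small neighbourhood of a multiple of the identity and $X/2\le\det B\le X$. In this proof $\EE$ refers to $\cB$. Put
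$$W(B)=\prod_{i=1}^d\Pi_{i,0}(B^{(i)}).$$
By \eqref{lip} the $i$th factor is independent of $v_i$ up to a factor $\approx1$. Its frozen version involves only the other, integral rows. So by Proposition~\ref{prQ} and Lemma~\ref{lem:count} the $d$ frozen factors are pseudorandom on $\cB$.

\smallskip\noindent{\it First moments.} Let $0\le f\le m^{2d}$ be a function on $\cX_i$ such that $f(B^{(i)})$ changes by a bounded factor as $v_i$ runs through the real cube $\cB_i$. By Lemma~\ref{lem:count} we may replace the other $d-1$ factors of $W$ by $1$. Once row $i$ is made real, the image of $\cB$ in $\cX_i$ has bounded density. Hence, up to a negligible term,
\begin{equation}\label{first}
\EE[Wf(B^{(i)})]\ll\int_{\cX_i}\Pi_{i,0}f.
\end{equation}
Suppose also that $f$ is $i$-smooth at $b^i(t_\ell)$. We apply Lemma~\ref{lem:glue} at $b^i(t_{s+1})$ for $s=0,\dots,\ell-1$, with the majorants $\Pi_{i,s+1}$ and $\nu_{ijs}$, $j\ne i$. This removes the factors $\nu_{ijs}$ one by one and gives
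\begin{equation}\label{second}
\int_{\cX_i}\Pi_{i,0}f\approx\int_{\cX_i}\Pi_{i,\ell}f.
\end{equation}

Let $q_i(B)$ be the index $q$ of $B^{(i)}\in\cX_i$, and let $\Omega$ be the event that $q_i=1$ for all $i$. On $\Omega$ every $B^{(i)}$ lies in all $\cY_{ij}$. Since $\Pi_{i,n-1}=1$, the estimates \eqref{mean}, \eqref{first} and \eqref{second} give
\begin{equation}\label{index}
\EE[W1_{\{q_i>y\}}]\ll y^{-1/2}+o(1).
\end{equation}
We claim that also
\begin{equation}\label{moment}
\EE[W1_\Omega\,\phi_{u,\delta}]\ll\delta^d\qquad\mbox{for }\delta_0\le\delta\le1,\ u\in\cC_\delta.
\end{equation}
Note that $\phi_{u,\delta}(B)\asymp\phi_{u,\delta}(B^{(i)})$. If $u$ lies in the $i$th tip, we argue as for \eqref{index} with $f=\phi_{u,\delta}1_{\cY_i}$.

If $u\in\Delta_{ij\ell}$, we take $f=\phi_{u,\delta}1_{\cY_{ij}}$. Then \eqref{first} and \eqref{second} apply, and $f$ is $j$-smooth at $b^i(t_{\ell+1})$. So Lemma~\ref{lem:glue} removes $\Pi_{i,\ell+1}$ and all $\nu_{ik\ell}$ with $k\ne j$, which leaves $\int_{\cX_i}\nu_{ij\ell}f$. We localize this integral as in the proof of Lemma~\ref{lem:glue}. By \eqref{lip}, the mean over a box changes by a bounded factor when $v_j$ is made real. Hence the integral is $\ll\int_{\cY_{ij}}\nu_{ij\ell}\phi_{u,\delta}+\varepsilon$, and Lemma~\ref{lem:local}(c) yields \eqref{moment}.

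\smallskip\noindent{\it The Zaremba index.} Let $\Omega(y)$ be the event that any $d-1$ rows are linearly independent modulo every prime $p\le y$. The local densities are positive and equal to $1-O(p^{-2})$. So $\Omega(y)$ has density at least $c_d>0$, independently of $y$. For fixed $y$ it is a finite union of residue classes, and each class is a product of conditions on single rows. Lemma~\ref{lem:count} gives $\EE[W1_{\Omega(y)}]\ge c_d-o(1)$. On $\Omega(y)\setminus\Omega$ some $q_i$ exceeds $y$. Taking $y$ large in \eqref{index}, we obtain $\EE[W1_\Omega]\gg1$.

Call a cell $u$ {\it bad} if $|a_uh|_\infty\le\delta_0/2$ for some nonzero $h\in B\ZZ^d$. By Lemma~\ref{lem:local}(a), the product of all normalizing factors $1/Z_A$ in $W$ is at most $e^{O(m^{1-4\kappa})}$. If $B\in\Omega$ has a bad cell in a core, then $W(B)\le e^{-m^2+O(m)}$. There are $O(Tm^{d-2})$ other cells, and by \eqref{moment} their total contribution is $O(m^{-3\kappa})$. So the set $\Omega'$ of all $B\in\Omega$ without bad cells satisfies $\EE[W1_{\Omega'}]\gg1$.

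Let $B\in\Omega'$, $L=B\ZZ^d$ and $N=\det B$. Since $q_i=1$, each unit vector generates $\ZZ^d/L$. Hence $L$ is the dual lattice of some $\cP(g,N)$ with all $g_i$ coprime to $N$. By \eqref{cover} we have $\varrho(g,N)\gg\varepsilon X$.

\smallskip\noindent{\it The sum $P_2$.} A set $\prod_k[-H_k,H_k]$ with all $H_k\ge1$ contains $O(H_1\cdots H_d/\varrho)$ nonzero points of $L$, by the usual subdivision argument (see \cite[Chapter~5]{Nie92}). Consequently $\Theta_{u,\delta}\ll1/\varepsilon$, so that $\phi_{u,\delta}=\Theta_{u,\delta}$ on $\Omega'$. Moreover, $O(Y(\log Y)^{d-1}/\varrho)$ nonzero points of $L$ have $r(h)\le Y$. We use this for the vectors with $r(h)\gg X$, and \eqref{cover} for the others. This gives
$$X^2P_2(g,N)\ll\frac{m^{d-1}}{\varepsilon}+\sum_{\delta}\delta^{-2d}\sum_{u\in\cC_\delta}\phi_{u,\delta}(B),$$
where $\delta$ runs through the numbers $2^s\delta_0\le1$, $s\ge0$. By \eqref{moment} and Markov's inequality, $P_2(g,N)\ll X^{-2}m^{d-1}/\varepsilon$ on a set $\Omega''\subseteq\Omega'$ with $\EE[W1_{\Omega''}]\gg1$. This proves both bounds of the theorem.

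Finally, $W\le X^{o(1)}$, so $\Omega''$ contains $X^{d-o(1)}$ matrices. They generate distinct lattices because $\cB$ is small. Each modulus accounts for at most $X^{d-1}$ of these.
\end{proof}

\section{The proof of Proposition~\ref{prS}}\label{sec:S}

We work in $\cX_{ij}$ with pivot $i$, at a position $b$ with $\min_kb_k\ge T/(2d)$. For $k\ne j$ let
$$\pi_k(x)f(B)=f((I+xe^{b_j-b_k}e_{jk})B).$$
These are commuting unitary flows. The first lemma concerns functions which oscillate along $\pi_i$ and are nearly constant along the other flows.

\begin{lem}\label{lem:ridge}
Let $K=e^{cT}$ with a constant $c>0$, and let $0<s\le K^{-2}$. Let $f$ have tame supremum norm, and assume
$$\Big\|\frac1s\int_0^s\pi_i(x)f\rd x\Big\|_2\approx0,\qquad\|\pi_k(x)f-f\|_2\approx0\quad(k\ne i,j,\ |x|\le sK).$$
Let $G_k$ be $k$-smooth for $k\ne i,j$. Then $\int f\prod_{k\ne i}G_k\approx0$ in each of the following cases:
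\begin{enumerate}[{\rm (A)}]
\item $G_j$ is $j$-smooth;
\item $f$ is $i$-smooth, and $|G_j|\le R_0$ and $|\pi_i(x)G_j-G_j|\le R_0|x|$ with $R_0$ tame.
\end{enumerate}
\end{lem}

\begin{proof}
We localize with an arbitrary tame parameter $R$ and replace $B$ by $a_bB$. On each box we freeze $v_k$ in $G_k$ for $k\ne i,j$. In case (A) we also freeze $v_j$ in $G_j$ and condition on $v_i=z$. In case (B) we replace $v_i$ by a fixed $z$ in $f$ only. By \eqref{mean} the errors are a fixed tame multiple of $R^{-1/2}$. So it suffices to show that the resulting mean is negligible for typical $z$.

Extend $f$ by zero for $v_j\notin\cB_j$. All translations below have negligible length, so this does not affect the hypotheses. Let $R_1$ be a tame bound for ten times the lengths of the rows, and put $s_r=sK^{(r+1)/d}$ for $0\le r\le d-1$. A function of $v_j$ and further variables is called {\it $r$-oscillating} if its Fourier transform in $v_j$ has negligible $L_2$ mass on $|\xi|\le1/(R_1s_r)$, on average over the further variables. For functions $F$ of tame size, Plancherel's theorem gives two facts.
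\begin{enumerate}[(i)]
\item If the average of $F$ over $v_j+xv$, $0\le x\le s_r$, has negligible $L_2$ norm for one of the other rows $v$, then $F$ is $r$-oscillating.
\item Let $F$ be $r$-oscillating and independent of a random row $v$. Then its average over $v_j+xv$, $0\le x\le s_{r+1}$, has negligible $L_2$ norm.
\end{enumerate}
For (ii) note that, for fixed $\xi\ne0$, the event $|\xi\cdot v|\le K^{-1/(2d)}|\xi|$ has negligible probability, also if $v$ is integral. Outside this event the Fourier multiplier is $O(R_1K^{-1/(2d)})$ when $|\xi|\ge1/(R_1s_r)$.

The flow $\pi_i$ translates $v_j$ along a multiple of $z$ with a factor in $[1/2,2]$. A long average consists of short ones up to a negligible error. So $F_0=f$ is $0$-oscillating by (i).

Now we double the $d-2$ integral rows one after the other. If $v_k$ is the next one and $v_k'$ is an independent copy, put $F_{r+1}=F_r(v_k)F_r(v_k')$. Average this over $v_j+xv_k$, $0\le x\le s_{r+1}$. By the second hypothesis, the first factor is invariant up to a negligible error. The second factor is independent of $v_k$, so its average is negligible by (ii). Thus $F_{r+1}$ is $(r+1)$-oscillating by (i).

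By the Cauchy--Schwarz inequality in each integral row, the $2^{d-2}$th power of our mean is at most a tame multiple of $\EE[F_{d-2}\tilde G]$. Here $\tilde G$ is the corresponding product of copies of $G_j$. In case (B), $F_{d-2}$ is independent of $v_i$, and $\tilde G$ changes negligibly under $v_j\mapsto v_j+xv_i$ for $0\le x\le s_{d-1}$. So (ii) with $v=v_i$ finishes the proof. In case (A), $\tilde G$ is independent of $v_j$, and we use (ii) with a new random $v\in\cB_i$.
\end{proof}

Let $K=e^{T/2}$, and let $M$ be the operator which averages over the $i$-moves
$$v_i\mapsto v_i+\sum_{k\ne i}y_ke^{b_i-b_k}v_k,\qquad|y_k|\le K.$$

\begin{lem}\label{lem:mix}
Let $G$ be a test, let $\bar G$ be its mean on $\cY_{ij}$, and put $D=(MG-\bar G)1_{\cY_{ij}}$. Then $\|D\|_2\approx0$.
\end{lem}

\begin{proof}
We have $\|D\|_2^2=\int fG$ with $f=MD$. The function $f$ has mean zero and tame size. It changes negligibly under the above moves with $|y_k|\le K^{3/4}$. Let $\sigma$ be its joint spectral measure for the flows $\pi_k$, in the variables $\xi_k$.

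For $k\ne i,j$, the move with the single parameter $y_k$ normalizes the flows and acts on the spectrum by the shear $\xi_i\mapsto\xi_i\pm y_k\xi_k$. So $\sigma$ is invariant under these shears for $|y_k|\le K^{1/2}$, up to a negligible error in total variation. The set $\{|\xi_i|<K^{1/4}|\xi_k|\}$ has $\gg K^{1/4}$ disjoint images under them. Therefore
\begin{equation}\label{align}
\sigma\{|\xi_i|<K^{1/4}|\xi_k|\}\approx0\qquad(k\ne i,j).
\end{equation}

Let $U(\lambda)$ and $V(\lambda)$ denote $U_t$ and $V_t$ for $t=b_i-b_j+\log\lambda$. The operator $U(\lambda)$ has the multiplier $(1+\xi_i^2/\lambda^2)^{-1}$. By Lemma~\ref{lem:gap},
$$\|U(K^{1/4})f\|_2\approx\|U(K^{1/4})V(K^{1/2})f\|_2\approx0.$$
On the other hand, $f$ has Lipschitz constant $e^{O(m)}$ along $\pi_i$. Up to a negligible error in $L_2$, it is therefore a sum of $O(m)$ functions $f_\lambda=(U(e\lambda)-U(\lambda))f$ with $\lambda\ge K^{1/4}$. These have tame size, and their multipliers are $O(\min(|\xi_i|/\lambda,\lambda/|\xi_i|))$.

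Put $K_1=K^{1/16}$ and $s=K_1/\lambda\le K_1^{-2}$. Averaging $f_\lambda$ along $\pi_i$ over $[0,s]$ makes the multiplier $O(1/K_1)$. For $|x|\le sK_1$, the multiplier of $\pi_k(x)f_\lambda-f_\lambda$ is $O(K_1^2|\xi_k/\xi_i|)$, which is $O(K^{-1/8})$ outside the set in \eqref{align}. So Lemma~\ref{lem:ridge}(A) applies with $K_1$ in place of $K$, and gives $\int f_\lambda G\approx0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prS}]
Flatness follows from \eqref{lip}. The definition of $\nu_A$ is symmetric in $i,j$. So we exchange the names, assume $A\subseteq Q_i^T(b)$, and prove $i$-uniformity.

Let $T'=Tm^\kappa$. Put $A'=A\cap Q_i^{T'}(b)$ if $T'\le d\min_kb_k$, and $A'=\emptyset$ otherwise. In both cases $\varepsilon|A\setminus A'|\ll Tm^{-2\kappa}$. So $\nu_A\le R\nu_{A'}$ with $R$ tame, by Lemma~\ref{lem:local}(a). In view of Lemma~\ref{lem:test} it remains to prove $\int(\nu_A-1)G\approx0$ for all tests $G$. By downward induction we may assume this for $A'$ at scale $T'$.

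By \eqref{lip}, $M$ changes $\nu_A$ by a factor $\approx1$. Hence $\int(\nu_A-1)G\approx\int\nu_AD$, and
$$\Big(\int\nu_A|D|\Big)^2\le R^2\int\nu_{A'}D^2=R^2\Big(\|D\|_2^2+\int(\nu_{A'}-1)(MG-\bar G)^2\Big).$$
The first term is negligible by Lemma~\ref{lem:mix}. For the second, note that conjugation by one of the moves in $M$ turns a small $k$-move into a $k$-move followed by an $i$-move, whose sizes are larger by a factor $K^{O(1)}$. This factor is tame at scale $T'$. Products of tests are tests, so $(MG-\bar G)^2$ is a combination of averages of tests at scale $T'$. The induction hypothesis now applies.
\end{proof}

\section{The proof of Proposition~\ref{prQ}}\label{sec:Q}

We may assume $T\le m-t_{\ell+1}$, since otherwise $\Pi^T_{i,\ell}=1$. Flatness follows from \eqref{lip}. Domination by a tame multiple of $\Pi_{i,\ell}^{Tm^\kappa}$ follows from \eqref{size} and Lemma~\ref{lem:local}(a). By Lemma~\ref{lem:test} it remains to prove, at every scale, that $\int(\Pi^T_{i,\ell}-1)G\approx0$ for each test $G$ at $b^i(t_\ell)$.

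Write $A_k=A^T_{ik\ell}$ and $\Sigma=\prod_{k\ne i}\nu_{A_k}$, so that $\Pi^T_{i,\ell}=\Sigma\,\Pi^T_{i,\ell+1}$. We use downward induction on $\ell$. By Proposition~\ref{prS} and Lemma~\ref{lem:glue} at $b^i(t_{\ell+1})$, we may replace $\Pi^T_{i,\ell+1}$ by $1$. So we have to show that
\begin{equation}\label{goal}
\int_{\cX_i}(\Sigma-1)G\approx0.
\end{equation}
For subsets of $A_k$, levels, normalizations and the operators $U_t$ refer to the pair $i,k$. Let $A_k(t)$ be the set of cells of $A_k$ of level at least $t$. Put $S=T/(10d)$, let $t_\ell+S\le t\le t_{\ell+1}$, and let $b=b^i(t-S)$. The factors $G_k$ of $G$ are $k$-smooth at $b$.

\medskip\noindent{\bf An auxiliary majorant.} Put $h_k^0=U_t\nu_{A_k(t+T/2)}$. We claim that $H_t=\prod_{k\ne i}h_k^0$ is an $i$-majorant of scale $T$ at $b$.

It is $i$-flat by \eqref{lipU}. By Lemma~\ref{lem:local}(b), $h_k^0-1$ is negligible in every fixed $L_p(\cX_{ik})$, and hence on every box with $v_i,v_k$ real. By \eqref{lipU}, rounding $v_k$ to an integer vector changes $\log h_k^0$ by a tame multiple of $e^{S-b_k}$, which is negligible. So $h_k^0-1$ is also negligible in $L_p$ on boxes with only $v_i$ real. By H\"older's inequality, $H_t-1$ is $i$-uniform.

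The same argument works at each higher scale $T'\le d\min_kb_k$, with the sets $A_k(t+T'/2)$ and with $S$ unchanged. The resulting functions, followed by the constant $1$, satisfy the required dominations by Lemma~\ref{lem:local}(a) and \eqref{size}. This proves the claim.

\medskip\noindent{\bf Telescoping.} Consider the products $\prod_{k\ne i}U_{s_k}\nu_{A_k}$. We start with all $s_k=t_\ell+S$ and raise the $s_k$ cyclically by $1$, until all of them lie in $(t_{\ell+1}-1,t_{\ell+1}]$. The first product is $H_{t_\ell+S}$, which may be replaced by $1$ in the integral against $G$, by Lemma~\ref{lem:glue}. The last product equals $\Sigma$ up to a factor $\approx1$, and $\int\Sigma$ is tame. There are $O(m)$ steps, so it suffices to consider one of them. Say $s_j$ is raised from $t$ to $t+1$, while $s_k\in\{t,t+1\}$ for the other $k$.

Let $A_k^+=A_k(t-S)$ and put
$$w_k=\nu_{A_k}/\nu_{A_k^+},\qquad h_k=U_{s_k}\nu_{A_k^+},\qquad h_j'=U_{t+1}\nu_{A_j^+},$$
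where $s_j=t$. The function $w_k$ involves only cells of level below $t-S$. So $U_{s_k}\nu_{A_k}$ equals $w_kh_k$ up to a factor $\approx1$, by \eqref{lip}, and likewise with $h_j'$.

Those cells lie in $Q_k(b)$, so $w_k$ is $k$-flat. By Lemma~\ref{lem:local}(a) and (d) it is bounded by a tame multiple of $\nu_{A_k\cap Q_k^T(b)}$. Hence it is a $k$-weight by Proposition~\ref{prS}. By Lemma~\ref{lem:local}(a) there is a tame $R_0$ with $h_k\le R_0h_k^0/2$ and $h_j'\le R_0h_j^0/2$. Together with \eqref{lipU} this shows that $\prod_kh_k$ is an $i$-weight, also with $h_j'$ in place of $h_j$. By Lemma~\ref{lem:glue}, \eqref{goal} follows once we know that
$$F=(h_j'-h_j)\prod_{k\ne i,j}h_k$$
is $i$-uniform at $b$.

\medskip\noindent{\bf Uniformity of $F$.} We replace $h_j'$ and each $h_k$ by their minima $\bar h_j'$ and $\bar h_k$ with $R_0$. The changes are at most $R_0|h_k^0-1|$, so they are negligible in every $L_p$. We shall apply Lemma~\ref{lem:ridge}(B) to $f=\bar h_j'-\bar h_j$. We do so at the position $b^*$ which arises from $b$ by adding $2S$ to the coordinates $i$ and $j$ and subtracting $4S/d$ from all coordinates. Note that $\min_kb_k^*\ge T/(2d)$ and $b_i^*-b_j^*=t-S$.

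Every $u\in A_j^+$ has level at least $t-S$ and satisfies $u_j-u_k\ge T$ for $k\ne i,j$. By \eqref{lipU}, $f$ is therefore $i$-smooth at $b^*$. For the same reason $\pi_k(x)$, $|x|\le1$, changes $f$ by at most a tame multiple of $e^{2S-T}$ when $k\ne i,j$. Moreover, $h_j'-h_j$ arises from $h_j$ by the multiplier
$$\frac{1+\xi_i^2e^{-2S}}{1+\xi_i^2e^{-2S-2}}-1\ll|\xi_i|e^{-S}.$$
So its average along $\pi_i$ over a length $s=e^{-S/2}$ has $L_2$ norm $O(e^{-S/2}\|h_j\|_2)$, which is negligible. Thus $f$ satisfies the hypotheses of Lemma~\ref{lem:ridge} with $K=e^{S/4}$.

Now take a small box at $b$, a point $z\in\cB_i$, and functions $\chi_k$, $k\ne i$, as in the definition of the cut norm. We must estimate
\begin{equation}\label{last}
\EE\Big[f^z\,\chi_j\prod_{k\ne i,j}\chi_k\bar h_k^z\Big].
\end{equation}
We make $v_j$ real, and round it to the nearest integer vector in all factors except $f$. As above, the error is negligible. Let $R$ be tame. In $f$ we let $v_i$ vary over a cube of side $e^{b_i}/R$ around $z$, and we insert Lipschitz cutoffs. This costs a fixed tame multiple of $1/R$. It turns \eqref{last} into a tame multiple of an integral $\int_{\cX_{ij}}f\prod_{k\ne i}G_k^*$. Here $G_j^*$ is $\chi_j$ times a cutoff, and for $k\ne i,j$ the factor $G_k^*$ is $\chi_k\bar h_k^z$ times a cutoff.

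The factor $G_j^*$ satisfies condition (B), because $\chi_j$ is independent of $v_j$ and the flow $\pi_i$ is the same at $b$ and $b^*$. For $k\ne i,j$ consider a $k$-move of small size $\eta$ at $b^*$. In the coordinates $a_bB$ it adds to $v_k$ multiples $O(\eta)$ of the rows other than $i,j$, and multiples $O(\eta e^{-2S})$ of the rows $i,j$. For the matrix with $v_i$ frozen and $v_j$ rounded, this is a $k$-move $I+E$ for which $\|E\|_b$ and $e^t|E_{ki}|$ are tame multiples of $\eta$. By \eqref{lipU}, $G_k^*$ is $k$-smooth at $b^*$.

Lemma~\ref{lem:ridge}(B) now shows that the integral is negligible. Since $R$ was arbitrary, \eqref{last} is negligible. This proves \eqref{goal} and completes the proof of Proposition~\ref{prQ}. \qed

\end{document}
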